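\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\cB}{\mathcal B}
\newcommand{\hB}{\widehat{\mathcal B}}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\oG}{\overline G}
\newcommand{\Pc}{\operatorname{Pc}}
\newcommand{\GL}{\operatorname{GL}}

\title{The Tits Alternative for Kac--Moody Groups\\ and the Hyperbolic Geometry of Their Buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be the minimal Kac--Moody group of an arbitrary generalized Cartan matrix $A$ over an arbitrary field. We prove that every finitely generated subgroup of $G$ is virtually solvable or contains a non-abelian free group. In characteristic zero, and over finitely generated fields, the same holds for all subgroups. The proof rests on a Gromov hyperbolic metric which we construct on the chambers of any building of finite rank. We use it to prove a trichotomy for arbitrary countable groups acting on irreducible buildings of non-spherical, non-affine type, and we describe the stabilizers of generic points at infinity. We also show that, for $A$ indecomposable of indefinite type, the compact real form $K$ of the complex adjoint group is acylindrically hyperbolic. In particular $K$ is not simple.
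\end{abstract}

\section{Introduction}

In 1972 J.~Tits proved that a finitely generated linear group either has a solvable subgroup of finite index or contains a non-abelian free group, and that finite generation is unnecessary in characteristic zero \cite{Tits72}. This dichotomy, the \emph{Tits alternative}, has become a basic test of how closely a class of groups resembles the linear groups. In this paper we prove it for the minimal Kac--Moody groups of Kac--Peterson \cite{KP} and Tits \cite{Tits87}.

In finite and affine type these groups are linear up to abelian extensions, and Tits' theorem applies. In indefinite type there is no such reduction. Over large finite fields, for instance, they give rise to finitely generated infinite simple groups \cite{CR}. The substitute for a linear representation is the action on the twin building $(\cB^+,\cB^-)$.

Carbone, Feingold and Freyn \cite{CFF} studied this building for complex groups of hyperbolic type, with the aim of using geometry to reach the algebraic structure of the group. They embedded it in the lightcone of the compact real form, equivariantly for the unitary form $K$, so that apartments become tessellated hyperbolic spaces. In rank~$2$ they constructed a building at infinity and computed the stabilizers of its chambers, which are solvable. They observed that higher rank would call for a different kind of structure at infinity. For a general indefinite matrix there is a further obstacle, since the apartments are no longer hyperbolic spaces and may contain many flats.

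Several results on free and amenable subgroups are known for buildings. Caprace and Fujiwara \cite{CF} found rank one isometries in Weyl-transitive groups. Caprace and L\'ecureux \cite{CLe} described the amenable groups acting properly on locally finite buildings. Karpinski, Osajda and Przytycki \cite{KOP} showed that a uniform lattice of a building is virtually abelian or contains a non-abelian free group. Tits alternatives are also known for suitable actions on CAT(0) cube complexes \cite{CS} and on two-dimensional CAT(0) complexes \cite{OP}. An arbitrary subgroup of a Kac--Moody group acts neither transitively, properly nor cocompactly, on a building of arbitrary dimension. As far as we know, the Tits alternative for these groups has remained open.

\subsection{Summary of results}

\begin{Theorem}\label{thm:tits}
Let $G$ be a minimal Kac--Moody group over a field $\F$. Every finitely generated subgroup of $G$ is virtually solvable or contains a non-abelian free group. If $\F$ has characteristic zero or is finitely generated, this holds for every subgroup of $G$.
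\end{Theorem}

The Cartan matrix is arbitrary and need not be symmetrizable. It follows that finitely generated torsion subgroups of $G$ are finite, and that $G$ has no subgroup of intermediate growth.

The main step concerns buildings in general. Call a Coxeter system of finite rank \emph{admissible} if it is irreducible, infinite, and not affine of rank at least $3$. The Weyl group of an indecomposable matrix of indefinite type is admissible. Call a group acting on a building \emph{locally bounded} if its finitely generated subgroups have bounded orbits.

\begin{Theorem}\label{thm:tri}
Let $\Gamma$ be a countable group of type-preserving automorphisms of a building of admissible type. Then at least one of the following holds.
\begin{enumerate}\itemsep=0pt
\item[$1.$] A subgroup of finite index in $\Gamma$ stabilizes a proper residue.
\item[$2.$] A subgroup of finite index in $\Gamma$ has a locally bounded commutator subgroup.
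\item[$3.$] $\Gamma$ contains a non-abelian free group.
\end{enumerate}
\end{Theorem}

No local finiteness of the building and no condition on stabilizers is assumed. The same geometry shows that the group $K$ of \cite{CFF} is very unlike a compact simple Lie group.

\begin{Theorem}\label{thm:K}
Let $K$ be the compact real form of a complex adjoint Kac--Moody group of indecomposable indefinite type. Then $K$ is acylindrically hyperbolic. In particular, $K$ has a non-trivial free normal subgroup, and every countable group embeds in a quotient of $K$.
\end{Theorem}

In Sections~\ref{sec:walls} and~\ref{sec:metric} we measure the distance between two chambers by counting walls between them which few other walls cross, and we prove that this metric is Gromov hyperbolic. Such metrics were introduced for cube complexes by Genevois \cite{Gen}; see \cite{PSZ} for an analogue in CAT(0) spaces. The difficulty in a building is that walls exist only inside apartments, and that retractions fold galleries. We control this through the boundedness of Lusztig's $a$-function, due to Chen and Hu \cite{CH}, of which we include a proof in the form we need. Section~\ref{sec:infinity} treats stabilizers of points at infinity, in the spirit of \cite{CLe}. Section~\ref{sec:main} proves Theorems~\ref{thm:tri} and~\ref{thm:tits}. There we use stationary measures to find finite orbits, as in \cite{DHS,Hor}. Section~\ref{sec:K} proves Theorem~\ref{thm:K}, whose rank~$2$ case can also be obtained from \cite{MO}.

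\section{Coxeter groups, buildings and Kac--Moody groups}

Our general references are \cite{AB} for buildings and \cite{BH} for CAT(0) spaces.

\subsection{Roots and walls}

Let $(W,S)$ be a Coxeter system with $S$ finite. We use the standard geometric representation, with form $(\cdot,\cdot)$ and roots of norm $1$, and identify a root with its half-space of chambers. A root which is a non-negative combination of $\alpha$ and $\beta$ contains $\alpha\cap\beta$. A pair of opposite roots has a \emph{wall} $m$ and a reflection $r_m$.

The walls of $\alpha\ne\pm\beta$ \emph{cross} if the four sets $\pm\alpha\cap\pm\beta$ are non-empty, and are \emph{disjoint} otherwise. They cross if and only if $|(\alpha,\beta)|<1$, and $\alpha,\beta$ are nested if and only if $(\alpha,\beta)\ge1$. A \emph{chain} is the sequence of walls of a strictly increasing sequence of roots. A wall which crosses two members of a chain crosses all members between them. Two walls through which a minimal gallery passes either cross, or form a chain in the order in which they are met.

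We write $\Pc(E)$ for the smallest parabolic subgroup containing the reflections in a set $E$ of walls. For $J\subset S$, let $J^\perp$ be the set of elements of $S\setminus J$ commuting with $J$. We use the following results.
\begin{itemize}\itemsep=2pt
\item[(W1)] There is a bound $N$ on the size of a set of pairwise crossing walls \cite{NR}.
\item[(W2)] (Grid lemma \cite[Lemma~2.8]{CM}.) There is a constant $N_0$ with the following property. Let $m_0,\dots,m_k$ and $n_0,\dots,n_l$ be chains with $k,l>2N_0$, each $m_i$ crossing each $n_j$. Then either $\Pc(m_0,\dots,m_k)$ is irreducible affine of rank at least $3$ and contains every $r_{n_j}$, or every $r_{n_j}$ centralizes $\Pc(m_{N_0},\dots,m_{k-N_0})$.
\item[(W3)] If $J\subset S$ has no spherical component and $w^{-1}W_Jw$ is a standard parabolic subgroup, then $w\in W_{J\cup J^\perp}$ \cite{Deo}, \cite[Section~3.1]{Kra}.
\item[(W4)] For each $j$, only finitely many walls are cut off from a given chamber by at most $j$ other walls \cite{BrH,Fu}.
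\item[(W5)] If $W$ is irreducible and infinite, the powers of a Coxeter element are reduced \cite{Spe}.
\end{itemize}

\subsection{Buildings and their CAT(0) realizations}

Let $\cB$ be a building of type $(W,S)$ with its complete apartment system. We regard it as a set of chambers, with $W$-valued distance $\delta$ and gallery distance $d$. All automorphisms are type-preserving.

The Davis realization $Y$ of $\cB$ is a complete finite-dimensional CAT(0) space \cite{Dav}. We write $|pq|$ for its metric and $\partial Y$ for its visual boundary. Identifying each chamber with its centre gives a quasi-isometry $(\cB,d)\to Y$. A group has bounded orbits if and only if it stabilizes a spherical residue.

In an apartment, a geodesic meets a wall at most once unless it is contained in it. Hence a geodesic segment or ray which lies in an apartment, or which starts at the centre of a chamber, is \emph{followed} by a minimal gallery, that is, one whose chambers meet it and cover it. Every minimal gallery, finite or not, lies in an apartment. A ray starting at a centre goes transversally through the walls of its gallery, and successive chambers whose interiors it meets are at distance at most $N$.
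\begin{itemize}\itemsep=2pt
\item[(Y1)] A group which permutes a downward directed family of non-empty closed convex subsets of $Y$ with empty intersection fixes a point of $\partial Y$ \cite[Theorem~1.1]{CLy}, \cite[Proposition~1.4]{BL}.
\item[(Y2)] Suppose $\cB$ is countable. Let $\Gamma$ be a countable group acting without a fixed point in $Y$, and let $\mu$ be a symmetric probability measure of full support on $\Gamma$. Then $\partial Y$ carries a $\mu$-stationary Borel probability measure.
\end{itemize}
Indeed, if there is no invariant flat, \cite[Theorem~1.1]{BDL} gives an equivariant measurable map from the Poisson boundary to $\partial Y$. Otherwise the round measure on the boundary of an invariant flat is invariant.

\subsection{Kac--Moody groups}

Let $G$ be a minimal Kac--Moody group over $\F$, with torus $T$ and twin building $(\cB^+,\cB^-)$; see \cite{Rem,Tits87}. Fix a sign. For $J\subset S$ let $R_J$ be the standard residue of type $J$, and let $\oG_J$ be the group which its stabilizer induces on it. This group is generated by the images of $T$ and of the root groups belonging to $J$.
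\begin{itemize}\itemsep=2pt
\item[(K1)] If $J$ is the disjoint union of commuting subsets $J_1,J_2$, then $R_J=R_{J_1}\times R_{J_2}$ and $\oG_J\le\oG_{J_1}\times\oG_{J_2}$.
\item[(K2)] If $W_J$ is finite, then $\oG_J$ is linear over $\F$. If $W_J$ is irreducible affine of rank at least $3$, then the corresponding Cartan submatrix is of affine type. In that case the commutator subgroup of $\oG_J$ lies in a central quotient of a linear group over $\F(t)$. See \cite[Appendix~2]{Tits85}, and \cite{Lou} for the twisted types in small characteristic.
\item[(K3)] The stabilizer of a pair of chambers in $\cB^+\times\cB^-$ is solvable, of derived length bounded in terms of the Cartan matrix.
\end{itemize}
In (K3) the stabilizer is conjugate to $T\ltimes U_w$, where $U_w=U^+\cap wU^-w^{-1}$. Caprace \cite{Cap} bounded the nilpotency class of the complex Lie algebra of $U_w$ independently of $w$. Since $U_w$ is the group of points of a smooth affine group scheme over $\Z$ \cite{Tits87}, the bound holds for $U_w$ over every field.

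\section{Separated walls}\label{sec:walls}

Put $L=N(2N_0+1)$.

\begin{Definition}
Two disjoint walls are \emph{separated} if no minimal gallery passes through more than $L$ walls which cross both of them. They are \emph{strongly separated} if no wall crosses both. For $x,y\in W$, let $D(x,y)$ be the largest number of pairwise separated walls among the walls between $x$ and $y$.
\end{Definition}

The function $D$ is symmetric and $W$-invariant, satisfies the triangle inequality, and is at most~$d$.

\begin{Lemma}\label{lem:add}
If $p$ lies on a minimal gallery from $x$ to $y$, then $D(x,y)\ge D(x,p)+D(p,y)-L-2$.
\end{Lemma}

\begin{proof}
Let $m_1,\dots,m_a$ and $n_1,\dots,n_b$ realize $D(x,p)$ and $D(p,y)$, in the order in which they are met. We may assume $a\ge3$ and $b>L$. If $n_j$ crosses $m_{a-1}$, it also crosses $m_a$, because it is met after $m_a$. So some $n_j$ with $j\le L+1$ is disjoint from $m_{a-1}$. Then $m_1,\dots,m_{a-1},n_j,\dots,n_b$ is a chain. After $m_{a-1}$ is removed, its members are pairwise separated.
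\end{proof}

\begin{Proposition}\label{prop:full}
Let $(W,S)$ be admissible, and let $c$ be an infinite minimal gallery in whose type every generator occurs infinitely often. Then $c$ passes through infinitely many pairwise separated walls. They can be chosen so that every gallery through two of them involves all generators.
\end{Proposition}

\begin{proof}
By (W1) and Ramsey's theorem, $c$ passes through an infinite chain $m_1,m_2,\dots$. Monotone sequences of parabolic subgroups stabilize. After dropping finitely many walls, we may therefore assume that $\Pi=\Pc(m_j\mid j\ge i)$ is independent of $i$. It is infinite and irreducible, since any two of the $r_{m_j}$ generate an infinite dihedral group.

Call $m_i,\dots,m_j$ a \emph{block} if $j-i>2N_0$ and $\Pc(m_{i+N_0},\dots,m_{j-N_0})=\Pi$. There is a block starting at every $i$. Let $n_0,\dots,n_l$, with $l>2N_0$, be a chain of walls each crossing all walls of some block. By (W2),
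\begin{equation}\label{eq:grid}
\text{$\Pi$ is affine of rank $\ge3$ and contains all $r_{n_k}$,\quad or\quad all $r_{n_k}$ centralize $\Pi$.}
\end{equation}

Suppose that $\Pi\neq W$. By (W3) and irreducibility, the normalizer of $\Pi$ is a proper parabolic subgroup. It is the stabilizer of a residue $R$. The reflections in the walls of any tail of $c$ generate $W$, so infinitely many walls of $c$ have $R$ entirely on one side. For all but finitely many of these it is the side on which $c$ starts. Choose a chain $n_0,\dots,n_l$ of such walls with $l>2N_0$. Each $m_i$ which is met after them has a panel beyond them and a panel in $R$, so it crosses all of them. By \eqref{eq:grid} the $r_{n_k}$ normalize $\Pi$ and hence stabilize $R$, a contradiction.

Thus $\Pi=W$. Both alternatives in \eqref{eq:grid} are now impossible, as $W$ is admissible and has trivial centre. By (W1) and Dilworth's theorem, any $L+1$ walls of a minimal gallery contain a chain with $2N_0+2$ members. So the two ends of a block are separated. Take infinitely many disjoint blocks and the first wall of each. These walls are pairwise separated. A gallery through two of them passes through a whole block, and so lies in no proper residue.
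\end{proof}

\section{A hyperbolic metric on the building}\label{sec:metric}

In this section $(W,S)$ is arbitrary, and $O(1)$ denotes a quantity bounded in terms of $(W,S)$. For chambers $x,y$ of $\cB$ put $D(x,y)=D(1,\delta(x,y))$. This function is invariant under automorphisms, and changes by at most $1$ when $y$ is replaced by an adjacent chamber.

\subsection{A minimal gallery seen from a chamber}

Fix a minimal gallery $c_0,\dots,c_q$ in an apartment $\Sigma$, and a chamber $z\in\cB$. Let $\beta_t$ be the root of $\Sigma$ containing $c_{t-1}$ but not $c_t$. Let $z_t\in\Sigma$ be the image of $z$ under the retraction centred at $c_t$, so that $\delta(c_t,z_t)=\delta(c_t,z)$. Call step $t$ \emph{up}, \emph{down} or \emph{level} according as $d(z,c_t)-d(z,c_{t-1})$ is $1$, $-1$ or $0$. By the building axioms,
\[
\text{up: } z_t=z_{t-1}\in\beta_t,\qquad
\text{down: } z_t=z_{t-1}\notin\beta_t,\qquad
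\text{level: } z_t=r_{\beta_t}z_{t-1}\in\beta_t.
\]
Put
\[
P_t=\{\beta_u\mid u\le t,\ z_t\in\beta_u\},\qquad F_t=\{\beta_u\mid u>t,\ z_t\notin\beta_u\}.
\]
The set $P_t$ consists of all roots which contain $c_0$ and $z_t$ but not $c_t$. No root of $P_t$ is contained in a root of $F_t$, so \emph{every root of $P_t$ crosses every root of $F_t$}. Counting walls in $\Sigma$, and using that retractions do not increase $d$, we get
\begin{equation}\label{eq:defect}
\begin{aligned}
e^-(t)&:=d(c_0,c_t)+d(c_t,z)-d(c_0,z)\le2|P_t|,\\
e^+(t)&:=d(z,c_t)+d(c_t,c_q)-d(z,c_q)\le2|F_t|.
\end{aligned}
\end{equation}

The next lemma is the theorem of Chen and Hu \cite{CH} in geometric form. The idea of producing pairwise crossing walls is also theirs.

\begin{Lemma}\label{lem:level}
There are at most $N$ level steps.
\end{Lemma}

\begin{proof}
We show by induction that $P_t$ contains as many pairwise crossing roots as there are level steps among the first $t$. If step $t$ is not level, then $P_{t-1}\subset P_t$.

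Suppose it is level, and let $Q\subset P_{t-1}$ be pairwise crossing. Put $\beta=\beta_t$, $r=r_\beta$, $x=c_0$ and $y=z_{t-1}$. Each $\gamma\in Q$ contains $x$ and $y$, and it crosses $\beta$ because $\beta\in F_{t-1}$. Neither $\gamma$ nor $r\gamma$ contains $c_t$. Hence $\g\relax$%
$\gamma\in P_t$ if and only if $y\in r\gamma$, and $r\gamma\in P_t$ if and only if $x\in r\gamma$. Since $r\gamma=\gamma-2(\gamma,\beta)\beta$, $x\in\beta$ and $y\in-\beta$, we have
\begin{equation}\label{eq:signs}
(\gamma,\beta)\ge0\ \Longrightarrow\ y\in r\gamma,\qquad
(\gamma,\beta)\le0\ \Longrightarrow\ x\in r\gamma.
\end{equation}

Call $\gamma\in Q$ \emph{large} if $r\gamma$ strictly contains a member of $Q$. In that case $r\gamma\notin Q$, and both $\gamma$ and $r\gamma$ lie in $P_t$. We \emph{mark} $\gamma$ if it is large and $(\gamma,\beta)>0$, or if it is not large, $(\gamma,\beta)<0$ and $r\gamma\notin Q$. Let $Q'$ consist of $\beta$, the unmarked roots, and the images under $r$ of the marked roots. Then $Q'\subset P_t$, $|Q'|=|Q|+1$, and $\beta$ crosses the other members of $Q'$.

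It remains to show that an unmarked $\gamma$ crosses $r\gamma'$ when $\gamma'$ is marked. Suppose not. These two roots share $x$ or $y$ by \eqref{eq:signs}, and both miss $c_t$, so they are strictly nested. Therefore
\[
1\le(\gamma,r\gamma')=(\gamma,\gamma')-2(\gamma,\beta)(\gamma',\beta),
\]
and $(\gamma,\beta)$ and $(\gamma',\beta)$ have opposite signs. Also $r\gamma\notin Q$, as it is strictly nested with $\gamma'$. If $\gamma\subsetneq r\gamma'$, then $\gamma'$ is large and $\gamma$ is not, since $\gamma''\subsetneq r\gamma\subsetneq\gamma'$ is impossible for $\gamma''\in Q$. If $r\gamma'\subsetneq\gamma$, then in the same way $\gamma$ is large and $\gamma'$ is not. In either case our rule marks both roots or neither, a contradiction.
\end{proof}

\begin{Proposition}\label{prop:key}
There are indices $a\le b$ with $D(c_a,c_b)\le3N+4$, $e^-(a)\le2L$ and $e^+(b)\le2L$. In particular, at most $2L$ steps before $c_a$ fail to be down, and at most $2L$ steps after $c_b$ fail to be up. Moreover,
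\begin{equation}\label{eq:proj}
D(z,c_t)=D(z,c_a)+D(c_a,c_t)+O(1)\qquad\text{for }0\le t\le q.
\end{equation}
\end{Proposition}

\begin{proof}
Let $a$ be the largest index with $e^-(a)\le2L$, and let $b\ge a$ be the smallest with $e^+(b)\le2L$. For $a<t<b$, both $P_t$ and $F_t$ have more than $L$ elements by \eqref{eq:defect}. Since they cross each other, neither contains a separated pair.

Consider a run of non-level steps from $c_t$ to $c_u$, where $a<t<u<b$. The roots of its up steps lie in $P_u$, and those of its down steps lie in $F_t$. So it passes through at most two pairwise separated walls. By Lemma~\ref{lem:level}, the gallery from $c_a$ to $c_b$ consists of at most $N+1$ such runs and at most $N+2$ further steps. This gives $D(c_a,c_b)\le3N+4$.

Along a run of non-level steps $z_t$ is constant. The triangle inequality in $\Sigma$ therefore gives \eqref{eq:proj} for $a\le t\le b$. After $c_b$, the gallery consists of at most $2L+1$ runs of up steps and at most $2L$ other steps. If all steps from $c_t$ to $c_u$ are up, then $c_t$ lies on a minimal gallery from $z$ to $c_u$, and Lemma~\ref{lem:add} gives $D(z,c_u)=D(z,c_t)+D(c_t,c_u)+O(1)$. Adding these equations and applying Lemma~\ref{lem:add} along $c$ gives \eqref{eq:proj} for $t\ge b$. The case $t\le a$ is symmetric.
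\end{proof}

\subsection{Hyperbolicity}

Write $(y|z)_x=\frac12\big(D(x,y)+D(x,z)-D(y,z)\big)$.

\begin{Theorem}\label{thm:hyp}
For all chambers $x,y,z,z'$ of $\cB$,
\[
D(x,y)\le D(x,z)+D(z,y)+O(1),\qquad (x|y)_z\ge\min\{(x|z')_z,(z'|y)_z\}-O(1).
\]
\end{Theorem}

\begin{proof}
Take a minimal gallery from $x$ to $y$, and let $p=c_a$ be the chamber given by Proposition~\ref{prop:key} for $z$. By \eqref{eq:proj} and Lemma~\ref{lem:add},
\begin{equation}\label{eq:gromov}
(x|y)_z=D(z,p)+O(1),\qquad (y|z)_x=D(x,p)+O(1).
\end{equation}
The first equation gives the first inequality. Let $p'$ be the corresponding chamber for $z'$. By symmetry we may assume that it lies between $p$ and $y$. Then
\begin{align*}
D(x,z')&=D(x,p)+D(p,p')+D(p',z')+O(1),\\
D(z,z')&\le D(z,p)+D(p,p')+D(p',z')+O(1).
\end{align*}
Hence $(x|z')_z\le D(z,p)+O(1)=(x|y)_z+O(1)$.
\end{proof}

Thus $D$ becomes a Gromov hyperbolic metric after a constant is added off the diagonal. By Lemma~\ref{lem:add}, minimal galleries are unparametrized rough geodesics for it. Let $\hB$ be the graph on the chambers in which $x$ and $y$ are adjacent when $D(x,y)$ is at most a fixed, sufficiently large constant. It is quasi-isometric to $(\cB,D)$, and it is a hyperbolic graph with the same Gromov boundary \cite{BS}.

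Large Gromov products also control the gallery distance, with an additive error.

\begin{Corollary}\label{cor:cross}
There is a constant $\kappa$, depending only on $(W,S)$, with the following properties.
\begin{enumerate}\itemsep=0pt
\item[$1.$] If $p$ lies on a minimal gallery from $x$ to $y$ and $D(x,p)\le(y|z)_x-\kappa$, then
\[d(x,p)+d(p,z)\le d(x,z)+2L.\]
\item[$2.$] If $D(x,x')\le(y|y')_x-4\kappa$, then
\[|d(x,y)-d(x,y')-d(x',y)+d(x',y')|\le4L.\]
\end{enumerate}
\end{Corollary}

\begin{proof}
(1) For $\kappa$ large, \eqref{eq:gromov} shows that $p$ precedes $c_a$. The function $e^-$ is non-decreasing.

(2) Choose $p$ on a minimal gallery from $x$ to $y$ with $D(x,p)=D(x,x')+2\kappa$. For $\kappa$ large this is possible, and we have $D(x,p)\le(y|y')_x-\kappa$ and $D(y,p)\le(x|x')_y-\kappa$. Applying (1) twice,
\[
d(x,y')+d(x',y)\ge d(x,p)+d(p,y')+d(x',p)+d(p,y)-4L\ge d(x,y)+d(x',y')-4L.
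\]
Now exchange $y$ and $y'$.
\end{proof}

\section{Points at infinity and their stabilizers}\label{sec:infinity}

In this section $(W,S)$ is admissible. For a residue $R$, let $\partial R\subset\partial Y$ be the closed set of endpoints of rays which stay at bounded distance from $R$.

\begin{Definition}
A point of $\partial Y$ is \emph{generic} if it lies in $\partial R$ for no proper residue $R$.
\end{Definition}

Proposition~\ref{prop:full} applies to every minimal gallery following a ray to a generic point.

\begin{Lemma}\label{lem:res}
There is an equivariant Borel map $\xi\mapsto R(\xi)$ from the non-generic points of the boundary of a countable building to its proper residues.
\end{Lemma}

\begin{proof}
Let $R$ be a residue of least rank with $\xi\in\partial R$, and let $J$ be its type. Then $J$ is non-empty and has no spherical component, since omitting such a component does not change the boundary. Let $R(\xi)$ be the residue of type $J\cup J^\perp$ containing $R$. It is proper because $W$ is irreducible.

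Let $R'$ be another choice. For $c\in R$, the gate property gives $d(c,\operatorname{proj}_RR')\le d(c,R')$. So $\xi$ lies in the boundary of the residue $\operatorname{proj}_RR'$, which must therefore equal $R$. By symmetry $R$ and $R'$ are parallel, so the shortest element of $\delta(R,R')$ conjugates $J$ to the type of $R'$. By (W3) this element lies in $W_{J\cup J^\perp}$. Thus $R'$ has type $J$ and gives the same $R(\xi)$. The map is Borel because it is determined by membership in the countably many closed sets $\partial R$.
\end{proof}

The next theorem is an analogue in every rank of the description of stabilizers of ends in \cite[Section~8]{CFF}. Its proof adapts the combinatorial sectors of \cite{CLe}.

\begin{Theorem}\label{thm:stab}
Let $\Gamma$ fix a generic point $\xi$. Then $\Gamma$ has a locally bounded normal subgroup $\Gamma_1$ such that $\Gamma/\Gamma_1$ is the quotient of a subgroup of $W$ by a finite normal subgroup.
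\end{Theorem}

\begin{proof}
Let $\Sigma\subset Y$ be an apartment with $\xi\in\partial\Sigma$. We say that a wall \emph{contains} $\xi$ if its reflection fixes $\xi$. Equivalently, rays to $\xi$ stay at bounded distance from it.

{\bf Part 1:} \emph{The walls of $\Sigma$ containing $\xi$ have a common point.} Suppose that two of them are disjoint. The group generated by their reflections yields a chain of $L+1$ walls containing $\xi$. Choose a ray to $\xi$ in each. By Proposition~\ref{prop:full}, a ray from a centre to $\xi$ goes through separated pairs of walls arbitrarily late, and its distance from these walls afterwards tends to infinity. A sufficiently late pair separates the initial points of our $L+1$ rays from their tails. It is then crossed by all $L+1$ walls, which is impossible.

So the walls containing $\xi$ cross pairwise, and there are finitely many. Their reflections are closed under conjugation by each other. Hence they generate a finite group, which fixes a point.

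Call a ray to $\xi$ \emph{central} if it lies in an apartment and in all walls of that apartment containing $\xi$. This does not depend on the apartment, since two apartments are isomorphic by a map fixing their intersection. By Part~1, $\Sigma$ contains a central ray $\rho$.

{\bf Part 2:} \emph{Every central ray $\rho'$ has a tail in $\Sigma$.} Let $(c_t)$ be a minimal gallery following $\rho$, and let $x$ be a chamber containing $\rho'(0)$. The integers $d(x,c_t)-t$ are non-increasing and bounded below, hence eventually constant. So $x$ and a tail of $(c_t)$ lie on one minimal gallery, and in one apartment $\Sigma'$. This apartment contains $\rho'$. Passing to a tail, we may assume $\rho\subset\Sigma\cap\Sigma'$.

The set $\Sigma\cap\Sigma'$ is an intersection of closed half-apartments $\alpha$ of $\Sigma'$. If the wall of $\alpha$ contains $\xi$, then $\rho'\subset\alpha$. Otherwise the distance from $\rho$ to this wall is convex and unbounded, so $\rho'$ has a tail in $\alpha$. All but finitely many of the $\alpha$ contain $\rho'(0)$, because they contain $\rho(0)$. These contain the whole of $\rho'$, by convexity. Hence one tail of $\rho'$ lies in every $\alpha$.

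{\bf Part 3:} Identify two parametrized central rays if they agree at all large times, and let $\mathcal G$ be the set of the resulting germs. The group $\Gamma$ acts on $\mathcal G$. By Part~2, so does the stabilizer $W_\xi$ of $\xi$ in the Weyl group of $\Sigma$.

For $\gamma\in\Gamma$, let $\varphi\colon\gamma\Sigma\to\Sigma$ be a type-preserving isomorphism fixing the intersection, and put $w=\varphi\circ\gamma|_\Sigma\in W$. By Part~2, applied to $\Sigma$ and to $\gamma\Sigma$, the map $\varphi$ fixes every germ. So $w\in W_\xi$, and $w$ and $\gamma$ act in the same way on $\mathcal G$. Thus the image of $\Gamma$ in the permutation group of $\mathcal G$ lies in that of $W_\xi$.

The kernel of the action of $W_\xi$ is finite, because point stabilizers in $W$ have bounded order. Let $\Gamma_1$ be the kernel of the action of $\Gamma$. Each finitely generated subgroup of $\Gamma_1$ fixes $\rho(t)$ for large $t$, so $\Gamma_1$ is locally bounded.
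\end{proof}

\begin{Proposition}\label{prop:eta}
A group which fixes a point $\eta\in\partial\hB$ fixes a point of $\partial Y$.
\end{Proposition}

\begin{proof}
We claim that for every chamber $x$ and every $\lambda>0$ there is a chamber $y$ such that
\begin{equation}\label{eq:drop}
|yz|\le|xz|-\lambda\qquad\text{for all chambers $z$ sufficiently near $\eta$.}
\end{equation}
Let $M$ be a large integer. Choose $z'$ such that $(z'|z)_x\ge3M$ for all $z$ near $\eta$, and choose $y$ on a minimal gallery from $x$ to $z'$ with $D(x,y)=2M$. For such $z$ we have $(y|z)_x\ge2M-O(1)$. Let $p$ be a chamber which meets the geodesic $[x,z]\subset Y$ and has $D(x,p)=M$. By the two parts of Corollary~\ref{cor:cross},
\[
d(p,y)-d(p,z)\le d(x,y)-d(x,z)+4L\le-d(y,z)+6L.
\]
So all but at most $6L$ steps of a minimal gallery from $p$ to $y$ are down with respect to $z$.

A down step does not increase the CAT(0) distance to $z$. Indeed, in a suitable apartment it reflects a centre to the side of a wall on which $z$ lies. Therefore
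\[
|yz|\le|pz|+O(1)\le|xz|-|xp|+O(1).
\]
Since $d(x,p)\ge M$, this proves \eqref{eq:drop} for $M$ large.

For each chamber $x$ put
\[
H(x)=\Big\{p\in Y\ \Big|\ \limsup_{z\to\eta}\big(|pz|-|xz|\big)\le0\Big\}.
\]
These sets are non-empty, closed and convex, and the group permutes them. If $y$ satisfies \eqref{eq:drop}, then $H(y)\subset H(x')$ whenever $|xx'|\le\lambda$, and $H(y)$ misses the open ball of radius $\lambda$ about $x$. So the family is directed and has empty intersection, and (Y1) applies.
\end{proof}

\section{The main theorems}\label{sec:main}

\subsection{Groups acting on one building}

\begin{Proposition}\label{prop:bounded}
Let a countable group $\Gamma$ act on a countable building of admissible type, with bounded orbits in $\hB$. Then $\Gamma$ has a finite orbit on the set of proper residues.
\end{Proposition}

\begin{proof}
We may assume that $\Gamma$ fixes no point of $Y$. Let $O=\Gamma x$ be an orbit of chambers, and let $M$ be a large number exceeding its $D$-diameter. For generic $\xi$, let $Z(\xi)$ be the set of chambers $y$ with $2M\le D(y,O)\le3M$ whose interior meets the ray $[x',\xi)$ for some $x'\in O$. This set is non-empty, because $D$ is unbounded along these rays by Proposition~\ref{prop:full}.

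We show that $Z(\xi)$ is bounded for $d$. Fix $y_1$ with $D(x,y_1)=10M$ on a minimal gallery following $[x,\xi)$. Let $y\in Z(\xi)$ belong to the ray $[x',\xi)$. Choose chambers $z$ and $z'$ far out on the galleries following the two rays. The rays are asymptotic, so $(z|z')_x$ can be made arbitrarily large. Theorem~\ref{thm:hyp} then gives
\[
(y_1|z')_{x'}\ge9M-O(1),\qquad (y|y_1)_{x'}\ge2M-O(1).
\]
As $D(x',y)\le4M+O(1)$, Corollary~\ref{cor:cross}(1) gives $d(x',y)\le d(x',y_1)+2L$. Corollary~\ref{cor:cross}(2) now gives $d(x,y)\le d(x,y_1)+6L$, a bound independent of $x'$ and $y$.

Assign to $\xi$ the spherical residue formed by the chambers containing the circumcentre of $Z(\xi)$. This assignment is $\Gamma$-equivariant. It is Borel, since each condition $y\in Z(\xi)$ is open among generic points, and the circumcentre of a bounded countable set is the limit of the circumcentres of an increasing finite exhaustion. Together with Lemma~\ref{lem:res}, we obtain an equivariant Borel map from $\partial Y$ to the countable set of proper residues.

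By (Y2) this set carries a stationary probability measure. The residues of largest mass form a finite set, which is $\Gamma$-invariant by stationarity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tri}]
Start with one orbit of chambers, and repeatedly adjoin an apartment through each pair of chambers, together with its $\Gamma$-translates. This produces a countable invariant subbuilding, so we may assume that $\cB$ is countable.

Suppose that $\Gamma$ has no non-abelian free subgroup. By the classification of actions on hyperbolic spaces \cite[Section~8]{Gro}, either $\Gamma$ has bounded orbits in $\hB$, or a subgroup $\Gamma_0$ of index at most $2$ fixes a point of $\partial\hB$. In the first case Proposition~\ref{prop:bounded} gives (1).

In the second case $\Gamma_0$ fixes a point $\xi\in\partial Y$, by Proposition~\ref{prop:eta}. If $\xi$ is not generic, then $\Gamma_0$ stabilizes $R(\xi)$, and (1) holds. If $\xi$ is generic, Theorem~\ref{thm:stab} gives $\Gamma_0/\Gamma_1\cong H/H_1$, with $\Gamma_1$ locally bounded, $H\le W$ and $H_1$ finite. The real linear group $H$ has no non-abelian free subgroup, so it is virtually solvable \cite{Tits72}. Since $W$ is a CAT(0) group, $H$ is virtually abelian \cite[Theorem~II.7.8]{BH}. This gives (2).
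\end{proof}

\subsection{Subgroups of Kac--Moody groups}

Call a field \emph{good} if it has characteristic zero, or if only finitely many of its elements are algebraic over the prime field. Finitely generated fields are good. If $\F$ is good, then so are $\F(t)$ and every ultrapower of $\F$. We record the following form of Tits' theorem.

\begin{Lemma}\label{lem:linear}
A linear group over a good field which has no non-abelian free subgroup is virtually solvable.
\end{Lemma}

\begin{proof}
In characteristic zero this is \cite[Theorem~1]{Tits72}. In characteristic $p$ the group is solvable-by-(locally finite), by \cite[Theorem~2]{Tits72}. We may assume that its Zariski closure is connected. Its image in the adjoint semisimple quotient of the closure is then a dense torsion subgroup, linear over a finite extension of the field. The eigenvalues of this image are roots of unity of bounded degree over a good field, so there are finitely many of them. Hence the image has finite exponent, and the semisimple quotient is trivial.
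\end{proof}

We write $\Gamma^{(j)}$ for the terms of the derived series.

\begin{Lemma}\label{lem:induct}
Let $\F$ be good, and let $\Gamma\le\oG_J$ be countable with no non-abelian free subgroup. Then there are a subgroup $\Gamma_0$ of finite index and an integer $j$ such that $\Gamma_0^{(j)}$ is locally bounded on $R_J$.
\end{Lemma}

\begin{proof}
We use induction on $|J|$. If $W_J$ is finite there is nothing to prove, and if it is reducible we use (K1). If it is irreducible affine of rank at least $3$, then $[\Gamma,\Gamma]$ is virtually solvable by (K2) and Lemma~\ref{lem:linear}, and hence so is $\Gamma$.

In the remaining case $W_J$ is admissible and Theorem~\ref{thm:tri} applies. Its alternative (2) is the desired conclusion. In alternative (1), a subgroup of finite index stabilizes a proper residue of $R_J$. After conjugation this residue is $R_{J'}$ with $J'\subsetneq J$. We apply the induction hypothesis to the induced subgroup of $\oG_{J'}$. A group which is bounded on $R_{J'}$ is bounded on $R_J$.
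\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tits}]
A finitely generated subgroup is defined over a finitely generated subfield. So it suffices to treat a subgroup $\Gamma\le G$ with no non-abelian free subgroup, over a good field $\F$.

Suppose first that $\Gamma$ is countable. By Lemma~\ref{lem:induct} there are $\Gamma_0$ of finite index and $j$ such that $\Delta=\Gamma_0^{(j)}$ is locally bounded on both $\cB^+$ and $\cB^-$. Write $\Delta$ as an increasing union of finitely generated subgroups $\Delta_i$. Each $\Delta_i$ stabilizes a spherical residue in each half of the twin building. By (K2) and (K3), its action on these two residues gives a homomorphism $\varphi_i\colon\Delta_i\to\GL_n(\F)$ whose kernel is solvable of derived length at most $e$. Here $n$ and $e$ do not depend on $i$.

The ultraproduct of the $\varphi_i$ along a non-principal ultrafilter is a linear representation of $\Delta$ over a good field. Any finitely many elements of its kernel lie in some $\ker\varphi_i$, so the kernel has derived length at most $e$. The image is virtually solvable by Lemma~\ref{lem:linear}. Extensions of virtually solvable groups are virtually solvable, so $\Delta$ and $\Gamma$ are virtually solvable.

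In general, all countable subgroups of $\Gamma$ are virtually solvable. Hence there is an $h$ such that every finitely generated subgroup has a solvable normal subgroup whose index and derived length are at most $h$; otherwise a sequence of counterexamples would generate a countable group which is not virtually solvable. An ultraproduct of the corresponding maps to the symmetric group $S_h$ is a homomorphism $\Gamma\to S_h$ with solvable kernel.
\end{proof}

\section{Normal subgroups of the compact real form}\label{sec:K}

\subsection{Strongly separated walls}

\begin{Lemma}\label{lem:strong}
An admissible Coxeter system has a strongly separated pair of walls such that every gallery through both involves all generators.
\end{Lemma}

\begin{proof}
Let $m_0,m_1$ be separated, and let $E(m_0,m_1)$ be the set of walls crossing both. We first show that it is finite. Choose chambers $c_i$ adjacent to $m_i$, and let $n\in E(m_0,m_1)$. A wall which cuts off $n$ from $c_0$ either separates $c_0$ from $c_1$, or crosses both $m_0$ and $m_1$. All such walls lie on one minimal gallery, so there are at most $L+d(c_0,c_1)$ of them. Now apply (W4).

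By (W5) and Proposition~\ref{prop:full}, there is a separated pair such that every gallery through both walls involves all generators. Choose one for which $E=E(m_0,m_1)$ is as small as possible, and suppose that $n\in E$. Let $(m_k)_{k\in\Z}$ be the chain of walls of $\langle r_{m_0},r_{m_1}\rangle$, and put $\tau=r_{m_1}r_{m_0}$, so that $\tau m_k=m_{k+2}$. By minimality, every wall in $E$ crosses every $m_k$. Thus $\tau$ permutes $E$, and a positive power of $\tau$ fixes $n$.

Some wall is disjoint from $n$. Otherwise, by (W1), the conjugates of $r_n$ would be finite in number and would generate a finite normal subgroup. An irreducible infinite Coxeter group has no such non-trivial subgroup. Reflecting, we obtain infinitely many walls disjoint from $n$. Choose one, $n'$, outside $E$.

The wall $n'$ equals, or lies on one side of, some $m_i$. Translate it by a suitable positive or negative power of $\tau$ fixing $n$. We obtain a wall $n''$ disjoint from $n$ such that $m_0,m_1,n''$ or $n'',m_0,m_1$ is a chain. The ends of this chain are crossed only by walls of $E\setminus\{n\}$, contrary to minimality. So $E$ is empty.
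\end{proof}

If a reduced word $b$ passes through a strongly separated pair, then
\begin{equation}\label{eq:overlap}
ub\text{ and }bv\text{ reduced}\quad\Longrightarrow\quad ubv\text{ reduced}.
\end{equation}
Indeed, a wall met both along $u$ and along $v$ would cross the two walls of the pair.

\begin{Lemma}\label{lem:word}
An admissible Coxeter system has a word $w$ which involves all generators, passes through a strongly separated pair, and has all its powers reduced, with $D(1,w^n)\ge n$.
\end{Lemma}

\begin{proof}
Take the pair from Lemma~\ref{lem:strong}, with $m_k$ and $\tau$ as above. A minimal gallery from $1$ to $\tau^n$ has length at most linear in $n$, and the number of walls $m_k$ through which it passes grows linearly. For large $n$ it therefore contains many disjoint subgalleries of bounded length, each passing through $L+3$ consecutive walls $m_k$. Two of them have the same type $b$, so some word $bvb$ is reduced.

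Put $w=bv$. By \eqref{eq:overlap} all powers of $w$ are reduced. Since $D(1,w)\ge L+3$, Lemma~\ref{lem:add} gives $D(1,w^n)\ge n$.
\end{proof}

\subsection{The action of $K$}

Let $G$ be complex and adjoint, of indecomposable indefinite type, and let $K$ be the fixed group of the Cartan--Chevalley involution. The group $K$ is transitive on the chambers of $\cB=\cB^+$, and the stabilizer in $K$ of the fundamental chamber $c$ lies in $T$; see \cite{KP} and \cite[Section~4.3]{CFF}.

\begin{proof}[Proof of Theorem~\ref{thm:K}]
Let $w$ be as in Lemma~\ref{lem:word}. The chambers at $W$-distance $w$ from $c$ form an affine space on which $T$ acts linearly. Its weights are the positive roots made negative by $w^{-1}$. These generate the root lattice, because $w$ involves all generators. So a chamber $c'$ with all coordinates non-zero has trivial stabilizer in the adjoint torus $T$.

Choose $g\in K$ with $gc=c'$. Then the pair $(c,gc)$ has trivial stabilizer in $K$. The translates of the gallery of type $w$ from $c$ to $gc$ under the powers of $g$ form a minimal gallery, and we call them its \emph{periods}. In particular $D(c,g^nc)\ge n$, so $g$ is loxodromic on $\hB$.

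We verify that $g$ is a WPD element. This means that for each $M$ there is an $n$ for which
\[
\Omega=\{k\in K\mid D(c,kc)\le M,\ D(g^nc,kg^nc)\le M\}
\]
is finite. For $k\in\Omega$, apply Proposition~\ref{prop:key} to the gallery from $c$ to $g^nc$ and the chamber $kc$. By \eqref{eq:proj}, $D(c,c_b)\le M+O(1)$. So, after a number of periods bounded in terms of $M$, at most $2L$ steps fail to be up with respect to $kc$. In the same way, before a bounded number of final periods, at most $2L$ steps fail to be down with respect to $kg^nc$.

Take $n$ large in terms of $M$. Then some period, from $g^ic$ to $g^{i+1}c$ with $0\le i<n$, is entirely up for $kc$ and entirely down for $kg^nc$. By \eqref{eq:overlap} it lies on a minimal gallery from $kc$ to $kg^nc$. Hence $k^{-1}$ maps $g^ic$ and $g^{i+1}c$ into the finite set of chambers on minimal galleries from $c$ to $g^nc$. The index $i$ and these two images determine $k$, so $\Omega$ is finite.

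The group $K$ is not virtually cyclic, so it is acylindrically hyperbolic by \cite[Theorem~1.2]{Osi}. The remaining assertions follow from \cite[Theorems~8.1 and~8.7]{DGO}.
\end{proof}

\section{Conclusion and further directions}

The lightcone model of \cite{CFF} shows that negative curvature is present in Kac--Moody buildings of hyperbolic type. The graph $\hB$ exhibits it in every indefinite type, over every field, and equivariantly for the whole group $G$. The Kac--Moody origin of the building enters the proof of Theorem~\ref{thm:tits} only through (K1)--(K3). For other groups acting on buildings, Theorem~\ref{thm:tri} leaves the affine residues of rank at least $3$ to be treated by different means.

We close with two questions. Is there a uniform Tits alternative for $G$, with free generators of bounded length in any finite generating set? Are the free normal subgroups of $K$ obtained in Theorem~\ref{thm:K} closed in the Kac--Peterson topology?

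\end{document}
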